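\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{P\'olya's shires and Gonchar's conjecture on the rows of the Pad\'e table}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Fabry's ratio theorem, a non-zero limit of the poles in the first row of the Pad\'e table of a power series is a singular point of that series. Gonchar conjectured that the same holds in every row, and Suetin confirmed this when all the poles of the row converge. We prove the conjecture without any assumption on the remaining poles, counting multiplicities and in a quantitative form. The proof assigns a different approximant to each cell of a Voronoi diagram on a flat cylinder and uses the mass carried by the edges to bound the remainders. A related argument proves Leighton's conjecture on natural boundaries of C-fractions for arbitrary exponents, under a stronger hypothesis on the coefficients.
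\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical background}

Fabry's ratio theorem \cite{Fa} states that if $f(z)=\sum f_kz^k$ and $f_k/f_{k+1}\to a\neq0$, then $a$ is a singular point of $f$ on its circle of convergence. These ratios are the poles in the first row of the Pad\'e table. The inverse problem for the $m$-th row asks what the poles of that row reveal about $f$.

In 1981 A.~A.~Gonchar \cite{Go1} showed that a pole of the $m$-th row tends to $a\ne0$ at a geometric rate exactly when $a$ is a pole of $f$ inside its $m$-th disc of meromorphy. He conjectured that convergence at any rate forces $a$ to be a singular point of $f$ in the closure of that disc.

Partial results are due to V.~V.~Vavilov, G.~L\'opez, V.~A.~Prokhorov and S.~P.~Suetin \cite{VLP,VPS}. The principal one is Suetin's theorem \cite{Su}, which gives the conclusion when \emph{all} $m$ poles have finite non-zero limits. V.~I.~Buslaev \cite{Bu1} extended that theorem to orthogonal, Faber and multipoint approximants. G.~L\'opez Lagomasino and Y.~Zaldivar Gerpe \cite{LZ} studied its Hermite--Pad\'e version. These works also assume that the whole denominator converges. See \cite{ABMS} for a survey. To our knowledge, the conjecture about a single converging pole has remained open for $m\geq2$.

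Our approach has a parallel in another subject. P\'olya's shire theorem places the zeros of high derivatives of a meromorphic function near the Voronoi diagram of its poles. R.~B\o gvad, B.~Shapiro, G.~Tahar and S.~Warakkagun \cite{BSTW} extended it to translation surfaces by the following scheme. In a flat coordinate, one contribution governs each Voronoi cell. A minimum modulus estimate controls the passage across the edges, and the Laplacian of the resulting potential is a positive measure on the edges. In \cite{BSTW} that measure counts zeros. Below a similar measure forces a large remainder to become still larger nearby, which is eventually impossible.

\subsection{Set-up and results}

Fix a formal power series $f$ and an integer $m\geq1$. For each $k\geq0$ there are polynomials $p_k$ and $q_k\not\equiv0$ with
\begin{equation}\label{eq:pade}
\deg p_k\leq k,\qquad \deg q_k\leq m,\qquad q_kf-p_k=O(z^{k+m+1}).
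\end{equation}
The quotient $\pi_k=p_k/q_k$ does not depend on their choice. The sequence $(\pi_k)$ is the \emph{$m$-th row} of the Pad\'e table.

Let $R_j$ be the radius of the largest disc centred at $0$ to which $f$ extends meromorphically with at most $j$ poles. If $f$ diverges, put $R_j=0$. Poles are always counted with multiplicity.

\begin{definition}
For $a\neq0$, let $\lambda(a)$ be the largest integer $\lambda$ such that every neighbourhood of $a$ contains at least $\lambda$ poles of $\pi_k$ for all large $k$.
\end{definition}

\begin{definition}
Let $0<|a|\leq R_m$. Suppose that a meromorphic function $F$ on a disc around $a$ agrees with $f$ on the part of that disc where $|z|<R_m$. Then $\nu(a)$ denotes the order of the pole of $F$ at $a$, with $\nu(a)=0$ if $F$ is holomorphic there. If no such $F$ exists, put $\nu(a)=\infty$. The point $a$ is \emph{singular} if $\nu(a)\geq1$. For $|a|>R_m$, put $\nu(a)=0$.
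\end{definition}

Our main result contains Gonchar's conjecture.

\begin{theorem}\label{thm:main}
For every formal power series $f$, every $m\geq1$ and every $a\neq0$,
\[
\lambda(a)\leq\nu(a).
\]
If $\lambda(a)\geq1$, then:
\begin{enumerate}
\item[(i)] $f$ has a positive radius of convergence and $|a|\leq R_{m-\lambda(a)}$;
\item[(ii)] $a$ is a singular point of $f$, and if it is a pole, its order is at least $\lambda(a)$.
\end{enumerate}
\end{theorem}

The conclusion is stable, with a bound that does not depend on $f$.

\begin{theorem}\label{thm:quant}
There is a constant $c_m>0$ with the following property. Let $a\neq0$ and $0<\delta\leq1$. Suppose that some function holomorphic in $\{|z-a|<\delta|a|\}$ agrees with $f$ on the part of this disc where $|z|<R_m$. (That part may be empty.) Then infinitely many $\pi_k$ have no pole in
\[
\{|z-a|<c_m\delta^{2m+1}|a|\}.
\]
\end{theorem}

\begin{remark}
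The difficulty lies on the circle $|z|=R_m$. Away from it we use the telescoping series of \cite{Go1} in a standard way, and we claim no novelty for that part. The idea of bounding normalised remainders across a regular arc, along selected indices, goes back to M.~Riesz and S.~Agmon \cite{Ag}. It is used for rows with convergent denominators in \cite{Su,LZ}. The new point is to obtain such a bound with no information on the denominators.
\end{remark}

Fabry's gap theorem also has a conjectural analogue for rational approximation. Consider a C-fraction
\begin{equation}\label{eq:cf}
f(z)=\cfrac{a_1z^{\alpha_1}}{1+\cfrac{a_2z^{\alpha_2}}{1+\cdots}},
\qquad a_n\neq0,\quad \alpha_n\in\{1,2,\dots\},\quad \alpha_n\to\infty .
\end{equation}
W.~Leighton conjectured that if $\log|a_n|=o(\alpha_n)$, then $f$ has no meromorphic continuation across any arc of the unit circle. Gonchar \cite{Go2} proved this for a class of exponents that includes all non-decreasing sequences; see also \cite{Bu2}. We remove every restriction on the exponents, but we ask more of the coefficients. The next result therefore does not settle Leighton's conjecture in full.

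\begin{theorem}\label{thm:cf}
Suppose that $\log|a_n|=O(\alpha_n^{1-\varepsilon})$ for some $\varepsilon>0$. Then \eqref{eq:cf} has no meromorphic continuation across any arc of the unit circle.
\end{theorem}

\subsection{A first example: the first row}

For $m=1$ and $f_kf_{k+1}\ne0$ one can take $q_k=f_k-f_{k+1}z$. Theorem~\ref{thm:main} is then Fabry's ratio theorem, which our proof does not use.

The inequality $\lambda\le\nu$ can be strict. For $f=(1-z)^{-1}+\log(1+z)$ the pole tends to $1$, so $\lambda(-1)=0$ while $\nu(-1)=\infty$.

\subsection{A second example: a wandering pole}

Take $m=2$ and
\[
f(z)=\frac1{1-z}+2\arctan z-\frac12\log(1+z^2).
\]
Here $R_2=1$ and $f_k=1+\chi_k/k$ for $k\ge1$, where $\chi_k=1,2,-1,-2$ for $k\equiv0,1,2,3\pmod 4$. A denominator is
\[
q_k(z)=k\det\begin{pmatrix}1&z&z^2\\ f_{k+1}&f_k&f_{k-1}\\ f_{k+2}&f_{k+1}&f_k\end{pmatrix}
=2(1-z)(\chi_k-\chi_{k+1}z)+O(1/k).
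\]
For large $k$ the solution of \eqref{eq:pade} is unique up to a scalar, so both zeros of $q_k$ are poles of $\pi_k$.

One pole tends to $1$, and by Gonchar's theorem the rate is not geometric. The other approaches $1/2$ for even $k$ and $-2$ for odd $k$, so Suetin's theorem does not apply. The regular point $1/2$ also shows that convergence along a subsequence is not enough in Theorem~\ref{thm:main}.

\subsection{Organisation of the paper}

\begin{itemize}
\item Section~\ref{sec:primer} collects basic facts about rows and states the key estimate.
\item Section~\ref{sec:away} proves this estimate away from the critical circle.
\item Section~\ref{sec:shires} proves it on the circle and deduces Theorems~\ref{thm:main} and~\ref{thm:quant}.
\item Section~\ref{sec:cf} proves Theorem~\ref{thm:cf}.
\item Section~\ref{sec:outlook} lists some remaining questions.
\end{itemize}

\section{Primer on rows of the Pad\'e table}\label{sec:primer}

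\subsection{Consecutive approximants}

The polynomial
\[
p_{k+1}q_k-p_kq_{k+1}=q_{k+1}(q_kf-p_k)-q_k(q_{k+1}f-p_{k+1})
\]
has degree at most $k+m+1$ and vanishes at $0$ to at least that order. Hence
\begin{equation}\label{eq:det}
p_{k+1}q_k-p_kq_{k+1}=z^kw_k,\qquad
\Delta_k:=\pi_{k+1}-\pi_k=\frac{z^kw_k}{q_kq_{k+1}},
\end{equation}
where $w_k$ is a constant multiple of $z^{m+1}$.

\subsection{The flat coordinate and the minimum modulus}

Replacing $f(z)$ by $f(az)$, we assume from now on that $a=1$. We use the flat coordinate $\zeta=\log z$ of the cylinder $(\mathbb C^*,dz/z)$ and regard functions of $z$ as functions of $\zeta$. Put $D_r=\{|\zeta|<r\}$.

Fix $0<\rho\leq1/10$, and let $\|\cdot\|$ be the maximum norm on $\overline D_{4\rho}$. We normalise the denominators and introduce two more symbols:
\[
\|q_k\|=1,\qquad A_k=\|w_k\|,\qquad \gamma=\frac1{2m}.
\]
Thus $|\Delta_k|\leq A_k|z|^k/|q_kq_{k+1}|$ on $D_{4\rho}$. Through Section~\ref{sec:shires}, the letters $c,C$ denote positive constants depending only on $m$. Integrals over discs are taken with respect to area.

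We shall often use two elementary facts. First, $(\sum x_j)^\gamma\leq\sum x_j^\gamma$ for $x_j\geq0$. Second, $|g|^\gamma$ is subharmonic when $g$ is holomorphic.

\begin{lemma}\label{lem:min}
For every $k$ there are points $\xi_{k,1},\dots,\xi_{k,m}\in\overline D_{4\rho}$ such that
\[
|q_k|\geq c\prod_{i=1}^m\frac{|\zeta-\xi_{k,i}|}{\rho}\quad\text{on }D_{4\rho}.
\]
Consequently $\int_{D_{4\rho}}|q_kq_{k+1}|^{-\gamma}\leq C\rho^2$.
\end{lemma}

\begin{proof}
Let $z-b$ be a linear factor of $q_k$, and let $\xi$ minimise $|e^\zeta-b|$ on $\overline D_{4\rho}$. On this disc,
\[
|e^\zeta-b|\geq\tfrac12|e^\zeta-e^\xi|\geq c|\zeta-\xi|,
\qquad \|z-b\|\leq|e^\zeta-b|+C\rho .
\]
It follows that $|e^\zeta-b|/\|z-b\|\geq c|\zeta-\xi|/\rho$. Multiply over the factors and use the submultiplicativity of the norm. If $\deg q_k<m$, choose the missing points arbitrarily.

By the inequality of arithmetic and geometric means, $|q_kq_{k+1}|^{-\gamma}$ is bounded by a sum of $2m$ functions of the form $C\rho/|\zeta-\xi|$. This gives the integral bound.
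\end{proof}

\subsection{The critical radius}

Define the \emph{critical radius} $R\in[0,\infty]$ by
\[
1/R=\limsup_{k\to\infty}A_k^{1/k}.
\]
All norms on polynomials of bounded degree are equivalent, so $R$ does not depend on $\rho$. The following lemma is standard; compare \cite{Go1}.

\begin{lemma}\label{lem:mero}
If $R>0$, then $f$ converges near $0$ and extends meromorphically to $\{|z|<R\}$. In this disc $\pi_k\to f$ almost everywhere, and $qf$ is holomorphic for every limit point $q$ of $(q_k)$. In particular $R\leq R_m$.
\end{lemma}

\begin{proof}
Let $r<R$. The proof of Lemma~\ref{lem:min} and the equivalence of norms show that $\int_{|z|<r}|q_kq_{k+1}|^{-\gamma}$ is bounded in $k$. Hence
\[
\sum_k\int_{|z|<r}|\Delta_k|^\gamma<\infty .
\]
So $\pi_k$ converges almost everywhere, and $\int_{|z|<r}|p_k|^\gamma$ is bounded. By subharmonicity, $(p_k)$ is locally bounded in $\{|z|<R\}$.

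Take a subsequence with $q_k\to q$, and refine it so that $p_k\to p$ locally uniformly. Then $q\not\equiv0$, and \eqref{eq:pade} gives $qf=p$ as formal series. All the assertions follow.
\end{proof}

If $A_k=0$ for all large $k$, then $R=\infty$ and $\pi_k=f$ for all large $k$. Theorems~\ref{thm:main} and~\ref{thm:quant} are obvious in that case. \emph{We therefore assume that $A_k>0$ for infinitely many $k$.}

Both theorems will follow from the next estimate.

\begin{proposition}\label{prop:key}
Let $\nu\geq0$ be an integer and put $h(\zeta)=(\zeta/4\rho)^\nu$. Suppose that $F$ is meromorphic near $\overline D_{4\rho}$, that $hF$ is holomorphic there, and that $F=f$ on $D_{4\rho}\cap\{|z|<R\}$. Put $F_*=0$ if $\log R<-3\rho$ and $F_*=F$ otherwise, and set
\[
E_k=h\,(q_kF_*-p_k).
\]
Then there are infinitely many $n$ with $A_n>0$ for which the holomorphic functions $G_k=E_k/(A_nz^n)$ satisfy
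\[
|G_k|\leq C\rho^{-2m}\quad\text{on }D_\rho,\qquad k\in\{n,n+1\}.
\]
\end{proposition}

Note that $|E_k|\leq|h|\,|F_*-\pi_k|$ and $|h|\leq1$ on $D_{4\rho}$. We write $\sigma=\log R$.

\section{Regions away from the critical circle}\label{sec:away}

\begin{proof}[Proof of Proposition~\ref{prop:key} for $|\sigma|>3\rho$]
Suppose first that $\sigma>3\rho$. Then $A_le^{3\rho l}\to0$. So there are infinitely many $n$ with $A_n>0$ and $A_le^{3\rho l}\leq A_ne^{3\rho n}$ for all $l\geq n$. By Lemma~\ref{lem:mero}, $F-\pi_k=\sum_{l\geq k}\Delta_l$ almost everywhere in $D_{2\rho}$. For $k\in\{n,n+1\}$ this gives
\[
|G_k|\leq\sum_{l\geq n}\frac{e^{-\rho(l-n)}}{|q_lq_{l+1}|}.
\]
Lemma~\ref{lem:min} yields $\int_{D_{2\rho}}|G_k|^\gamma\leq C\rho$. The mean value inequality on discs of radius $\rho$ now gives $|G_k|^\gamma\leq C/\rho$ on $D_\rho$, as required.

Suppose next that $\sigma<-3\rho$, which includes the case $R=0$. Then $A_le^{-3\rho l}$ is unbounded. Let $n$ run through the indices at which it exceeds all its previous values. Since $\pi_k=\pi_0+\sum_{l<k}\Delta_l$, on $D_{2\rho}$ we have
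\[
|G_k|\leq\frac{|\pi_0|}{A_ne^{-3\rho n}}+\sum_{l\leq n}\frac{e^{-\rho(n-l)}}{|q_lq_{l+1}|},
\qquad k\in\{n,n+1\}.
\]
The function $|\pi_0|^\gamma$ is integrable and $A_ne^{-3\rho n}\to\infty$. For large $n$ we conclude as before.
\end{proof}

\section{Shires along the critical circle}\label{sec:shires}

Until \S\ref{sub:end} we assume $|\sigma|\leq3\rho$. Put $s=\Re\zeta-\sigma$, so that $|s|\leq7\rho<1$ on $D_{4\rho}$.

\subsection{A Voronoi diagram on the cylinder}

Let $b_k=\log A_k+k\sigma\in[-\infty,\infty)$. Then $\limsup b_k/k=0$. Let $N\to\infty$ along a sequence on which $b_N/N\to0$. All statements below concern sufficiently large $N$ in this sequence.

Set
\[
\beta=\max_{0\leq k\leq2N}\Big(b_k-\frac{(k-N)^2}N\Big),
\]
and let $n$ attain the maximum. Since $b_N\leq\beta\leq b_n\le\max_{k\leq2N}b_k$, both $\beta$ and $b_n$ are $o(N)$. Hence $A_n>0$ and $n=N+o(N)$. These will be the indices $n$ of Proposition~\ref{prop:key}.

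For $0\leq k\leq2N$ define the harmonic function
\[
L_k(\zeta)=\beta+\frac{(k-N)^2}N+ks .
\]
By construction,
\begin{equation}\label{eq:major}
A_k|z|^k\leq e^{L_k},\qquad A_n|z|^n=e^{L_n}.
\end{equation}
Completing the square gives
\begin{equation}\label{eq:square}
L_k=\Big(\beta+Ns-\frac N4s^2\Big)+\frac N4(s-s_k)^2,\qquad s_k=\frac{2(N-k)}N .
\end{equation}
So the smallest $L_k$ at a point belongs to the nearest of the closed geodesics $\{s=s_k\}$. We call the Voronoi cells of these geodesics \emph{shires}.

Let $k(\zeta)$ be the index of the shire containing $\zeta\in D_{4\rho}$, with ties broken arbitrarily. Then $|s-s_{k(\zeta)}|\leq1/N$. Define
\[
\Phi_k=\log|E_k|-L_k,\qquad H(\zeta)=\Phi_{k(\zeta)}(\zeta).
\]
Each $\Phi_k$ is subharmonic on $D_{4\rho}$ (or identically $-\infty$). This is where the continuation of $f$ across the circle enters.

We begin with a rough bound.

\begin{lemma}\label{lem:rough}
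There are numbers $\varepsilon_N\to0$ such that $\Phi_k\leq\varepsilon_NN$ on $D_{3\rho}$ for all $0\leq k\leq2N$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. In this proof $B$ denotes constants independent of $k$ and $N$. We have $A_l|z|^l\leq Be^{l(s+\varepsilon)}$ for all $l$.

Where $s\leq-2\varepsilon$, Lemma~\ref{lem:mero} gives, almost everywhere,
\[
|E_k|\leq Be^{k(s+\varepsilon)}\sum_{l\geq k}\frac{e^{-\varepsilon(l-k)}}{|q_lq_{l+1}|}.
\]
Where $s>-2\varepsilon$, we use $\pi_k=\pi_0+\sum_{l<k}\Delta_l$ and $s+3\varepsilon>\varepsilon$ to get
\[
|E_k|\leq Be^{k(s+3\varepsilon)}\Big(|hF|+|\pi_0|+\sum_{l<k}\frac{e^{-\varepsilon(k-l)}}{|q_lq_{l+1}|}\Big).
\]
By Lemma~\ref{lem:min}, the subharmonic functions $(|E_k|e^{-k(s+3\varepsilon)})^\gamma$ have bounded integrals over $D_{4\rho}$. They are therefore uniformly bounded on $D_{3\rho}$. It follows that $\Phi_k\leq\log B+6\varepsilon N-\beta$ there. Since $\beta=o(N)$ and $\varepsilon$ is arbitrary, the lemma follows.
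\end{proof}

\subsection{Crossing the edges}

Let $X$ be the union of the discs of radius $N^{-3}$ around the points $\xi_{k,i}$ of Lemma~\ref{lem:min}, for $0\leq k\leq2N+1$. For these $k$,
\begin{equation}\label{eq:offX}
N^{-4m}\leq|q_k|\leq1\quad\text{on }D_{4\rho}\setminus X .
\end{equation}
Put $\Lambda=10m\log N$.

\begin{lemma}\label{lem:cross}
For $\zeta\in D_{4\rho}\setminus X$ and $0\leq k\leq2N$,
\[
\Phi_k(\zeta)\leq\Lambda+\max\Big\{0,\ H(\zeta)-\frac N4(s-s_k)^2\Big\}.
\]
\end{lemma}

\begin{proof}
Let $I$ be the set of $l$ with $\min(k,k(\zeta))\leq l<\max(k,k(\zeta))$. Write $F-\pi_k=(F-\pi_{k(\zeta)})\pm\sum_{l\in I}\Delta_l$. By \eqref{eq:major} and \eqref{eq:offX},
\begin{equation}\label{eq:transfer}
|E_k|\leq N^{4m}|E_{k(\zeta)}|+\sum_{l\in I}\frac{e^{L_l}}{|q_lq_{l+1}|}.
\end{equation}
The sequence $L_l(\zeta)$ is convex in $l$ and is smallest at $l=k(\zeta)$. So $L_l\leq L_k$ for $l\in I$, and the sum is at most $2N^{8m+1}e^{L_k}$. Moreover \eqref{eq:square} gives
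\begin{equation}\label{eq:gain}
L_k-L_{k(\zeta)}\geq\frac N4(s-s_k)^2-1 .
\end{equation}
Divide \eqref{eq:transfer} by $e^{L_k}$ and take logarithms.
\end{proof}

\subsection{Growth forced by the edges}

The Laplacian of $-\min_kL_k$ is the length measure on the edges between the shires. The edges are $2/N$ apart, so this measure has mean density $N/2$. Lemma~\ref{lem:cross} suggests that $H$ inherits this mass wherever it is large, and should then grow by $Nr^2/8$ within distance $r$. The next proof makes this precise. It follows the pattern of the non-degeneracy lemma for the obstacle problem \cite{Ca}.

\begin{lemma}\label{lem:growth}
We have $H<16\Lambda$ on $D_{2\rho}$.
\end{lemma}

\begin{proof}
\emph{First step.} Suppose that $H(\zeta_0)\geq M\geq16\Lambda$ and that the closed disc of radius $2\sqrt{M/N}$ around $\zeta_0$ lies in $D_{3\rho}$. We claim that this disc contains a point $\zeta_1$ with $H(\zeta_1)\geq5M/4$.

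The radii $r$ for which the circle $|\zeta-\zeta_0|=r$ meets $X$ form a set of measure at most $CN^{-2}$. We can therefore choose such a circle that avoids $X$ and has $3M\leq Nr^2\leq4M$.

Let $k=k(\zeta_0)$. Apply the maximum principle to the subharmonic function
\[
\Phi_k(\zeta)+\frac N8\Re\big((\zeta-\zeta_0)^2\big).
\]
It gives a point $\zeta_1=\zeta_0+x+iy$ on the circle with
\[
\Phi_k(\zeta_1)\geq M-\frac N8(x^2-y^2)\geq\frac M2>\Lambda .
\]
Thus at $\zeta_1$ the maximum in Lemma~\ref{lem:cross} equals its second entry. Since $|s(\zeta_0)-s_k|\leq1/N$ and $|x|\le1$, we have $\frac N4(s(\zeta_1)-s_k)^2\geq\frac N4x^2-1$. Therefore
\begin{align*}
H(\zeta_1)&\geq M-\frac N8(x^2-y^2)+\frac N4x^2-\Lambda-1\\
&=M+\frac{Nr^2}8-\Lambda-1\ \geq\ \frac{11}8M-2\Lambda\ \geq\ \frac54M .
\end{align*}

\emph{Second step.} Suppose that $H(\zeta_0)\geq16\Lambda$ for some $\zeta_0\in D_{2\rho}$. Iterate the first step to get points $\zeta_j$ with
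\[
H(\zeta_j)\geq M_j:=16\Lambda\,(5/4)^j .
\]
If $\zeta_j\in D_{3\rho}$ has been constructed, then $M_j\leq\varepsilon_NN$ by Lemma~\ref{lem:rough}. Hence
\[
\sum_{i=0}^j2\sqrt{M_i/N}\leq20\sqrt{\varepsilon_N}<\rho .
\]
So the disc needed for the next step also lies in $D_{3\rho}$, and the construction never stops. This contradicts $M_j\leq\varepsilon_NN$.
\end{proof}

\subsection{Returning to the selected index}

\begin{proof}[Proof of Proposition~\ref{prop:key} for $|\sigma|\leq3\rho$]
Let $k\in\{n,n+1\}$ and put $t=s-s_n$. Since $s_n\to0$, we have $|t|\leq6\rho$ on $D_{2\rho}$.

Let $\zeta\in D_{2\rho}\setminus X$. Every index $l$ in the sum \eqref{eq:transfer} lies between $n$ and $k(\zeta)$, endpoints included. For $l\neq n$, the number $d=s_l-s_n$ then has the sign of $t$, and $|d|=2|l-n|/N\leq|t|+1/N$. By \eqref{eq:square},
\[
L_l-L_n=-\frac N4|d|\,(2|t|-|d|)\leq1-\frac{|l-n|\,|t|}2 .
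\]
Divide \eqref{eq:transfer} by $e^{L_n}$. Using Lemma~\ref{lem:growth} and \eqref{eq:gain} for the index $n$, we obtain
\begin{equation}\label{eq:final}
|G_k|\leq e^{17\Lambda-Nt^2/4}+S,\qquad
S=\sum_{l=0}^{2N}\frac{e^{1-|l-n||t|/2}}{|q_lq_{l+1}|}.
\end{equation}

We now average $\log|G_k|$ over a disc $D$ of radius $\rho$ centred at a point of $D_\rho$. There are three contributions.

On $X\cap D$, Lemma~\ref{lem:rough} gives $\log|G_k|\leq\varepsilon_NN+L_k-L_n\leq N$. The area of $X$ is at most $CN^{-5}$, so this contribution is at most $o(1)$.

The positive part of $17\Lambda-Nt^2/4$ has integral at most $C\Lambda^{3/2}N^{-1/2}$ over $D$. This is also $o(1)$.

Finally, for $0<|t|\leq6\rho$ and $j\geq0$,
\[
e^{-\gamma j|t|/2}\leq\frac{C}{(1+j|t|)^{2}}\leq\Big(\frac{6\rho}{|t|}\Big)^2\frac{C}{(1+\rho j)^{2}}.
\]
Hence $S^\gamma\leq C(6\rho/|t|)^2\,Y$, where
\[
Y=\sum_{l=0}^{2N}\frac{|q_lq_{l+1}|^{-\gamma}}{(1+\rho|l-n|)^2}\geq1 .
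\]
By Lemma~\ref{lem:min}, the mean of $Y$ over $D$ is at most $C/\rho$. The mean of $\log(6\rho/|t|)$ is at most $C$. By concavity of the logarithm, the mean of $\log^+S$ is at most $2m\log(1/\rho)+C$.

Together with \eqref{eq:final}, these bounds show that the mean of $\log|G_k|$ over $D$ is at most $2m\log(1/\rho)+C$. As $\log|G_k|$ is subharmonic, $|G_k|\leq C\rho^{-2m}$ at the centre of $D$.
\end{proof}

\subsection{Proofs of the main theorems}\label{sub:end}

We again allow any value of $\sigma$. For the indices $n$ of Proposition~\ref{prop:key}, identity \eqref{eq:det} becomes
\begin{equation}\label{eq:bezout}
q_{n+1}G_n-q_nG_{n+1}=h\,\frac{w_n}{A_n}.
\end{equation}
Here $w_n/A_n$ is a multiple of $z^{m+1}$ of norm $1$. Its modulus at $\zeta=0$ is $e^{-4\rho(m+1)}\geq c$.

\begin{corollary}\label{cor:count}
Under the hypotheses of Proposition~\ref{prop:key}, $\lambda(1)\leq\nu$.
\end{corollary}

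\begin{proof}
Pass to a subsequence along which $q_n$, $q_{n+1}$, $w_n/A_n$, $G_n$ and $G_{n+1}$ converge locally uniformly in $D_\rho$. The poles of $\pi_k$ are zeros of $q_k$. So the limits of $q_n$ and $q_{n+1}$ vanish at $\zeta=0$ to order at least $\lambda(1)$, and so does the limit of the left side of \eqref{eq:bezout}. The limit of the right side vanishes there to order exactly $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $a=1$ and $\lambda(1)\geq1$.

If $R<1$, choose $\rho$ so small that $D_{4\rho}$ misses $\{|z|<R\}$. Corollary~\ref{cor:count} with $F=0$ and $\nu=0$ gives a contradiction. Hence $R\geq1$, and Lemma~\ref{lem:mero} shows that $f$ converges near $0$.

Let $q$ be a limit point of $(q_k)$. It has degree at most $m$ and a zero of order at least $\lambda(1)$ at $z=1$. Since $qf$ is holomorphic in the unit disc, $f$ has at most $m-\lambda(1)$ poles there. This proves (i).

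If $\nu(1)<\infty$, let $F$ be the continuation in the definition of $\nu(1)$. Because $R\leq R_m$, Proposition~\ref{prop:key} applies to $F$ with $\nu=\nu(1)$ and small $\rho$. Corollary~\ref{cor:count} gives $\lambda(1)\leq\nu(1)$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Take $a=1$, $\rho=\delta/10$ and $\nu=0$. The disc $\overline D_{4\rho}$ lies in $\{|z-1|<\delta\}$, so Proposition~\ref{prop:key} applies. Evaluating \eqref{eq:bezout} at $\zeta=0$ shows that one of $q_n,q_{n+1}$ has modulus at least $c\rho^{2m}$ there.

By Cauchy's estimate, its derivative in $\zeta$ is bounded by $1/(3\rho)$ on $D_\rho$. So it has no zero with $|\zeta|<c\rho^{2m+1}$. This happens for infinitely many $n$.
\end{proof}

\section{Application to continued fractions}\label{sec:cf}

For C-fractions the denominators have unbounded degree. We again compare remainders with different indices, and Jensen's formula takes the place of Lemma~\ref{lem:min}. The notation of this section is independent of the previous ones. Constants may depend on the fraction and on its assumed continuation.

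\subsection{Convergents}

Put $c_j=a_jz^{\alpha_j}$. Call a set of integers \emph{sparse} if it contains no two consecutive ones. Define
\[
K[i,k]=\sum_{J\subset[i,k],\ J\text{ sparse}}\ \prod_{j\in J}c_j ,
\]
with $K[i,k]=1$ for $k<i$. The convergents of \eqref{eq:cf} are $P_n/Q_n$, where $P_n=c_1K[3,n]$ and $Q_n=K[2,n]$. The recurrence $Y_k=Y_{k-1}+c_kY_{k-2}$, satisfied by both sequences, gives
\begin{equation}\label{eq:cfdet}
P_kQ_n-P_nQ_k=(-1)^nc_1\cdots c_{n+1}K[n+3,k],\qquad k>n .
\end{equation}

The $c_j$ tend to $0$ locally uniformly in the unit disc. Worpitzky's theorem states that a continued fraction with partial denominators $1$ and partial numerators of modulus at most $1/4$ converges uniformly to a value of modulus at most $1/2$. So the tails $T_j=c_j/(1+T_{j+1})$ are meromorphic in the disc, $f=T_1$, and $T_j\to0$ locally uniformly.

Put $E_n=Q_nf-P_n$. Induction on $n$ gives
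\begin{equation}\label{eq:cfrem}
E_n=(-1)^nT_1\cdots T_{n+1}=(-1)^n\frac{c_1\cdots c_{n+1}}{(1+T_2)\cdots(1+T_{n+2})}.
\end{equation}
Consequently
\begin{equation}\label{eq:inside}
\log\big|E_n/(c_1\cdots c_{n+1})\big|\leq o(n)
\end{equation}
uniformly on compact subsets of the punctured disc that contain no pole of $f$. At any point where every $1+T_j$ is finite and non-zero, the left side is also at least $-o(n)$. This covers all points of the punctured disc outside a countable set.

\subsection{Proof of Theorem~\ref{thm:cf}}

Suppose that $f$ continues meromorphically across an arc. After a rotation, $f$ is holomorphic near $\overline D_{4\rho}$ for some $\rho\le1/10$, in the coordinate $\zeta=\log z$. Write $s=\Re\zeta$ and $\ell_j=\log|c_j|$.

We may assume $\varepsilon\leq1/2$. With $\kappa=(1-\varepsilon)/\varepsilon\geq1$, Young's inequality gives
\begin{equation}\label{eq:young}
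|\ell_j-\alpha_js|\leq\tfrac12\alpha_j|s|+C|s|^{-\kappa}.
\end{equation}

Put $S_n=\alpha_1+\dots+\alpha_n$. For $t>S_1$, define $n=n(t)$ and $\theta\in(0,1]$ by $t=S_n+\theta\alpha_{n+1}$. Then $n(t)=o(t)$. Set
\[
L_t=\ell_1+\dots+\ell_n+\theta\ell_{n+1},\qquad
u_t=\log|E_n|-L_t,\qquad U(t,r)=\sup_{D_r}u_t^+ .
\]
Each $u_t$ is subharmonic on $D_{4\rho}$.

\smallskip
\emph{First step: direct bounds.} We have $|E_n|\leq C2^n\max_J\prod_{j\in J}|c_j|$, the maximum being over sparse sets $J\subset[1,n]$. Such a set omits at least one member of each pair $\{2i-1,2i\}$. Put
\[
\mu_n=\sum_{i\leq n/2}\min(\alpha_{2i-1},\alpha_{2i}),
\]
and note that $\mu_n/n\to\infty$. By \eqref{eq:young},
\begin{equation}\label{eq:right}
u_t\leq Cns^{-\kappa}-\tfrac12\mu_ns\qquad(s>0).
\end{equation}

Fix $\eta>0$. The same bound on $E_n$, together with $\log|a_j|=o(\alpha_j)$, gives $u_t\leq\eta t+o(t)$ for $s\geq-\eta$. For $s\leq-\eta$ and large $n$ we have $\ell_{n+1}\leq0$, so \eqref{eq:inside} gives $u_t\leq o(n)$. Since $\eta$ is arbitrary,
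\begin{equation}\label{eq:apriori}
U(t,4\rho)=o(t).
\end{equation}

\smallskip
\emph{Second step: changing the index.} Let $t'>t$ and $k=n(t')$. We have
\[
Q_kE_n=Q_nE_k+(P_kQ_n-P_nQ_k).
\]
For $s<0$, \eqref{eq:young} gives $\log|K[i,j]|\leq Ck|s|^{-\kappa}$ whenever $j\leq k$. It also gives $(1-\theta)\ell_{n+1}\le C|s|^{-\kappa}$ and
\[
L_{t'}-L_t\leq-\tfrac12(t'-t)|s|+Ck|s|^{-\kappa}.
\]
Using \eqref{eq:cfdet}, we obtain for $s<0$
\begin{equation}\label{eq:left}
u_t\leq Ck|s|^{-\kappa}+\log^+\frac1{|Q_k|}+\Big(u_{t'}-\tfrac12(t'-t)|s|\Big)^+ .
\end{equation}
Since $Q_k(0)=1$, Jensen's formula bounds the mean of $\log^+(1/|Q_k|)$ on $|z|=e^s$ by that of $\log^+|Q_k|$, hence by $Ck|s|^{-\kappa}$.

Let $p=1/(2\kappa)\leq1/2$, let $r<r'\leq4\rho$, and put $U'=U(t',r')$. On $D_{r'}$ the last term of \eqref{eq:left} is at most $U'$, and it vanishes for $|s|>2U'/(t'-t)$. Raise \eqref{eq:left} and the positive part of \eqref{eq:right} to the power $p$ and integrate, using H\"older's inequality on each circle. This gives
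\[
\int_{D_{r'}}(u_t^+)^p\leq Ck^p+C\,\frac{(U')^{p+1}}{t'-t}.
\]

We use the Hardy--Littlewood inequality: if $v\geq0$ is subharmonic near a closed disc of radius $\varrho$, then $v^p\leq C_p\varrho^{-2}\int v^p$ at its centre. To see this, let $\xi$ maximise $v\,d^{2/p}$, where $d$ is the distance to the boundary. Then $v\leq2^{2/p}v(\xi)$ within distance $d(\xi)/2$ of $\xi$. The mean value inequality on that smaller disc gives $v(\xi)^pd(\xi)^2\leq C_p\int v^p$, which implies the claim.

Applied to $v=u_t^+$, it yields
\begin{equation}\label{eq:iter}
U(t,r)\leq\frac{C}{(r'-r)^{2/p}}\Big(n(t')+U'\Big(\frac{U'}{t'-t}\Big)^{1/p}\Big).
\end{equation}

\smallskip
\emph{Third step: iteration.} For large $T$ put
\[
t_i=(2+2^{-i})T,\quad r_i=(3+2^{-i})\rho,\quad
x_i=\frac{U(t_i,r_i)}T,\quad y=\frac{n(3T)}T>0.
\]
Since $1/p\geq2$, \eqref{eq:iter} gives a constant $B>1$ such that
\[
x_{i+1}\leq B^{i+1}(y+x_i^3)\qquad\text{whenever }x_i\leq1 .
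\]
By \eqref{eq:apriori}, $2B^2x_0^2\leq1$ for large $T$. By induction, $x_i\leq x_0B^{-i}$ as long as $x_j^3>y$ for all $j<i$. So there is an $i$ with $x_i\le1$ and $x_i^3\leq y$.

Apply \eqref{eq:iter} once more, with $(t,r)=(T,2\rho)$ and $(t',r')=(t_i,r_i)$. We get
\begin{equation}\label{eq:good}
U(T,2\rho)\leq C\,n(3T).
\end{equation}

\smallskip
\emph{Fourth step: the contradiction.} There are infinitely many $j$ with $n(3S_{j+1})\leq10j$. Otherwise $S_{10j+1}<3S_{j+1}$ for all large $j$, and iterating this contradicts $S_k\geq k$.

For such a $j$ take $T=S_{j+1}$, so that $n(T)=j$ and $\theta=1$. By \eqref{eq:good}, $u_T\leq Cj$ on $D_{2\rho}$. By the observation after \eqref{eq:inside}, we can fix a point $\zeta_*\in(-\rho/2,0)$ at which $u_T(\zeta_*)\geq-o(j)$.

The circle of radius $\rho$ around $\zeta_*$ lies in $D_{2\rho}$ and contains a fixed arc on which $s\geq\rho/4$. On that arc, \eqref{eq:right} gives $u_T\leq Cj-\rho\mu_j/8$. The mean value inequality now yields
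\[
-o(j)\leq Cj-c\mu_j .
\]
This contradicts $\mu_j/j\to\infty$. \qed

\section{Outlook}\label{sec:outlook}

\noindent
{\bf 1.} (The size of the pole-free disc) The exponent $2m+1$ in Theorem~\ref{thm:quant} cannot be replaced by a number smaller than $1$, as functions with one simple pole show. We do not know the best exponent, or whether it is bounded in $m$.

\medskip\noindent
{\bf 2.} (Other tables) The results of \cite{Bu1,LZ} suggest versions of Theorem~\ref{thm:main} for orthogonal, Faber and Hermite--Pad\'e approximants. The argument of Section~\ref{sec:shires} is local. The missing ingredient is a suitable replacement for \eqref{eq:det}.

\medskip\noindent
{\bf 3.} (Leighton's conjecture) The hypothesis of Theorem~\ref{thm:cf} enters through the power bound \eqref{eq:young}. If only $\log|a_n|=o(\alpha_n)$ is known, the circles $|c_n|=1$ may approach the unit circle arbitrarily slowly. Our method would then need a lower bound for $|Q_k|$ between these circles that is stronger than the one given by Jensen's formula.

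\begin{thebibliography}{ABMS}

\bibitem[Ag]{Ag} S.~Agmon, \emph{Sur les s\'eries de Dirichlet}, Ann. Sci. \'Ecole Norm. Sup. (3) 66 (1949).

\bibitem[ABMS]{ABMS} A.~I.~Aptekarev, V.~I.~Buslaev, A.~Mart\'inez-Finkelshtein, S.~P.~Suetin, \emph{Pad\'e approximants, continued fractions, and orthogonal polynomials}, Russian Math. Surveys 66 (2011).

\bibitem[BSTW]{BSTW} R.~B\o gvad, B.~Shapiro, G.~Tahar, S.~Warakkagun, \emph{The translation geometry of P\'olya's shires}, arXiv:2503.07895.

\bibitem[Bu1]{Bu1} V.~I.~Buslaev, \emph{An analogue of Fabry's theorem for generalized Pad\'e approximants}, Sb. Math. 200 (2009).

\bibitem[Bu2]{Bu2} V.~I.~Buslaev, \emph{On singular points of meromorphic functions determined by continued fractions}, Math. Notes 103 (2018).

\bibitem[Ca]{Ca} L.~A.~Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998).

\bibitem[Fa]{Fa} E.~Fabry, \emph{Sur les points singuliers d'une fonction donn\'ee par son d\'eveloppement en s\'erie et l'impossibilit\'e du prolongement analytique dans des cas tr\`es g\'en\'eraux}, Ann. Sci. \'Ecole Norm. Sup. (3) 13 (1896).

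\bibitem[Go1]{Go1} A.~A.~Gonchar, \emph{Poles of rows of the Pad\'e table and meromorphic continuation of functions}, Mat. Sb. 115(157) (1981).

\bibitem[Go2]{Go2} A.~A.~Gonchar, \emph{Singular points of meromorphic functions defined by their expansion in a C-fraction}, Sb. Math. 197 (2006).

\bibitem[LZ]{LZ} G.~L\'opez Lagomasino, Y.~Zaldivar Gerpe, \emph{Inverse results on row sequences of Hermite--Pad\'e approximation}, Proc. Steklov Inst. Math. 298 (2017).

\bibitem[Su]{Su} S.~P.~Suetin, \emph{On an inverse problem for the $m$th row of the Pad\'e table}, Mat. Sb. 124(166) (1984).

\bibitem[VLP]{VLP} V.~V.~Vavilov, G.~L\'opez, V.~A.~Prokhorov, \emph{On an inverse problem for the rows of a Pad\'e table}, Mat. Sb. 110(152) (1979).

\bibitem[VPS]{VPS} V.~V.~Vavilov, V.~A.~Prokhorov, S.~P.~Suetin, \emph{The poles of the $m$th row of the Pad\'e table and the singular points of a function}, Mat. Sb. 122(164) (1983).

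\end{thebibliography}

\end{document}
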